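# Hamiltonian stable minimal Lagrangian surfaces in ℂP²: an elementary proof, for every orientable genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Urbano classified the Hamiltonian stable minimal Lagrangian surfaces in $\mathbb{CP}^2$ that are orientable of genus at most 4, or nonorientable with $\chi\ge-1$. He also proved that $\mathbb{RP}^2$ is the only nonorientable minimal Lagrangian surface of least index. We give a short, self-contained proof of all three statements. In the orientable case we construct a 21-parameter linear family of test functions and impose 20 linear conditions. The genus plays no role, so the Clifford torus is the only orientable Hamiltonian stable example in any genus.

## 1. Introduction

Let $\Phi:\Sigma\to\mathbb{CP}^2$ be a minimal Lagrangian immersion of a closed connected surface, where $\mathbb{CP}^2$ has holomorphic sectional curvature 4. Write $\chi=\chi(\Sigma)$ and $\Delta=\operatorname{div}\nabla$.

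By Oh's formula [O], when normal fields are identified with 1-forms $\eta$, the second variation of area is $\int(|d\eta|^2+|\delta\eta|^2-6|\eta|^2)$. The Hodge decomposition therefore gives the Morse index as
$$\operatorname{Ind}=b_1(\Sigma)+\operatorname{Ind}_0+\operatorname{Ind}_1. \tag{1}$$
Here $\operatorname{Ind}_0$ and $\operatorname{Ind}_1$ count the Laplace eigenvalues in $(0,6)$ on functions and on 2-forms, respectively. As in [O, U2], *Hamiltonian stability* means $\operatorname{Ind}_0=0$. Equivalently,
$$Q(f):=\int_\Sigma\big(|\nabla f|^2-6f^2\big)\ge0\qquad\text{whenever }\int_\Sigma f=0 .$$
The two basic examples, always understood up to congruence, are the totally geodesic $\mathbb{RP}^2$ and the Clifford torus $\{|z_0|=|z_1|=|z_2|\}$.

**Theorem.**

* **(a)** If $\Sigma$ is orientable, of any genus, then $\Phi$ is Hamiltonian stable if and only if it is an embedding onto the Clifford torus.
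* **(b)** If $\Sigma$ is nonorientable and $\chi\ge-1$, then $\Phi$ is Hamiltonian stable if and only if it is an embedding onto $\mathbb{RP}^2$. If $\Sigma$ is a Klein bottle, then $\operatorname{Ind}_0\ge2$.
* **(c)** If $\Sigma$ is nonorientable, then $\operatorname{Ind}_1\ge1$ and $\operatorname{Ind}\ge3$. Moreover, $\operatorname{Ind}=3$ if and only if $\Phi$ is an embedding onto $\mathbb{RP}^2$.

### Previous results

Oh [O] proved that the two examples are Hamiltonian stable. Urbano [U1] proved (a) for tori; see also Haskins [H]. The best previous results I know are those of Urbano [U2]. He proved (a) for genus at most 4, all of (b), and (c), except that $\operatorname{Ind}_1\ge1$ was obtained only for $\chi\ge-1$.

Luo, Ma and Yin [LMY] recently showed that the Clifford torus is the only *embedded* closed orientable minimal Lagrangian surface. That result does not address immersed surfaces, which exist with arbitrarily large genus [HK, HPO].

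### What is new

The proof in [U2] uses the following ingredients:

* Brill–Noether theory and conformal balancing;
* an existence theorem for equivariant meromorphic functions of low degree;
* the Montiel–Urbano area–multiplicity inequality with its equality case, and a non-embedding theorem;
* the earlier classification of stable tori;
* Nadirashvili's bound on eigenvalue multiplicities;
* a classification of symmetric minimal Lagrangian Klein bottles by elliptic functions, with closing conditions and explicit nodal counts.

The proof below uses none of these. Part (a) follows from a dimension count and the signs of four $2\times2$ matrices and four numbers. The bound $\operatorname{Ind}_1\ge1$ follows from the product rule. Part (b) follows from the Poincaré–Hopf theorem and a Fourier expansion.

Besides (1) and textbook differential geometry and spectral theory, we quote only Courant's nodal domain theorem and the local structure of nodal sets. The removal of the topological restrictions from (a) and from $\operatorname{Ind}_1\ge1$ is, to my knowledge, also new.

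Some ideas are borrowed. The normalized lift of §2 is standard; see for instance [LMY, §2], where cubing is also used to remove its ambiguity. The eigenfunctions $f_A$ of §4 and their relation to Killing fields are used in [U2]. The use of a pencil of eigenfunctions with a common zero of high order goes back to Besson [B] and Nadirashvili [N]. Everything needed from these ideas is proved below.

## 2. The cube of the horizontal lift

Since $\Phi$ is Lagrangian, the Hopf connection is flat along $\Phi$. So locally $\Phi=[x]$ for a horizontal map $x$ into $S^5\subset\mathbb C^3$. Identify an orthonormal tangent frame $e_1,e_2$ with its image under $dx$. Then $(x,e_1,e_2)$ is a unitary basis, and, summing over repeated indices,
$$\partial_jx=e_j,\qquad \partial_je_k=-\delta_{jk}x+\nabla_je_k+iC_{jkl}e_l. \tag{2}$$

The second fundamental form $C$ is totally symmetric and trace-free. The Codazzi equation says that $\nabla C$ is totally symmetric. Hence $C$ is divergence-free, and is locally the real part of a holomorphic cubic differential. The Gauss equation is $K=1-\frac12|C|^2$.

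As $C$ is trace-free, (2) shows that $\Delta x=-2x$ and that $\det(x,e_1,e_2)$ is constant. Given an orientation, multiply $x$ by a unit constant so that this determinant is 1 for positive frames. This determines $x$ up to a cube root of unity. Reversing the orientation replaces $x$ by $-x$.

Put
$$y=e_1,\qquad z=e_2,\qquad \rho=y^2+z^2,\qquad V=\operatorname{Sym}^3\mathbb C^3,$$
with products taken in the symmetric algebra of $\mathbb C^3$. Thus $V$ is a fixed vector space, whose elements can be written at each point as complex cubic polynomials in $x,y,z$. We regard $V$ as a **real** Euclidean space of dimension 20, using the real part of its standard Hermitian product.

If $\Sigma$ is oriented, $x^3:\Sigma\to V$ is globally defined. The product rule and the orthogonality of monomials give
$$(\Delta+6)x^3=6x\rho\neq0,\qquad \langle x^3,x\rho\rangle=0. \tag{3}$$
Extend $Q$ to $V$-valued functions by summing over components. Then $Q(x^3)=0$, although $x^3$ is not an eigenfunction.

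**Proposition 1.** If $\Sigma$ is nonorientable, then $\operatorname{Ind}_1\ge1$.

*Proof.* The 2-forms on $\Sigma$ are the odd functions on its connected orientation cover. The lowest eigenvalue on odd functions is positive. If it were at least 6, the odd map $x^3$ would minimize $Q$ among odd maps. It would then satisfy $(\Delta+6)x^3=0$, contrary to (3). ∎

On an orientable surface the same argument would prove Hamiltonian instability if $x^3$ had mean zero. We now show how to correct the mean without increasing $Q$.

## 3. Orientable surfaces

### 3.1. The correction

For a special unitary basis $(x,y,z)$ put
$$q=y^2-z^2,\qquad r=y^3-3yz^2,\qquad \tilde r=z^3-3y^2z,\qquad W=\operatorname{span}_{\mathbb R}\{\rho,\ iq,\ iyz\}.$$
Define a symmetric real-linear operator $D$ on $V$ by its eigenspaces:

| subspace | $\mathbb Rx^3$ | $xW$ | $i(\mathbb Rx^3\oplus xW)$ | cubics even in $x$ |
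|---|---|---|---|---|
| eigenvalue of $D$ | 6 | 0 | 4 | 3 |

The space $W$ is preserved by the derivations sending $(y,z)$ to $(z,-y)$, $(iy,-iz)$ and $(iz,iy)$. These span $\mathfrak{su}(2)$, so $D=D_x$ depends only on $x\in S^5$. By construction $D_{gx}=gD_xg^{-1}$ for $g\in SU(3)$. In particular, $D_x$ is unchanged when $x$ is multiplied by a cube root of unity. On an oriented $\Sigma$ we thus obtain a smooth map $D:\Sigma\to\operatorname{End}_{\mathbb R}V$.

**Lemma 2.** At every point of $\Sigma$, the symmetric operator $M=(\Delta+6)D$ satisfies $M(x\rho)=48x\rho$ and
$$\langle Dc,Mc\rangle\ge0\qquad\text{for all }c\in V.$$
Its kernel consists of the cubics
$$ax^3+iR,\qquad R=s(2x^3-3x\rho)+(\ell_1y+\ell_2z)(4x^2-\rho)+mr+\tilde m\tilde r, \tag{4}$$
where $a,s,\ell_1,\ell_2,m,\tilde m$ are real.

*Proof.* Since $x$ is minimal in $S^5$, $\Delta D$ is the sum of the second derivatives of $D_x$ along the great circles tangent to $y$ and $z$. These circles are orbits of rotations in $SU(3)$, whose generators act on $V$ as
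$$X=y\partial_x-x\partial_y,\qquad Y=z\partial_x-x\partial_z.$$
Equivariance gives $\Delta D=[X,[X,D]]+[Y,[Y,D]]$. With $H=D-3$ and $\Omega=X^2+Y^2$, this becomes
$$M=\Omega H+H\Omega-2(XHX+YHY)+6H+18. \tag{5}$$

All these operators preserve the cubics with real coefficients and the cubics with imaginary coefficients. On either space, $H$ kills the cubics even in $x$. It multiplies $x^3$ by $\alpha$, $x\rho$ by $\beta$, and both $xq$ and $xyz$ by $\gamma$, where
$$(\alpha,\beta,\gamma)=(3,-3,1)\ \text{ on real cubics},\qquad (\alpha,\beta,\gamma)=(1,1,-3)\ \text{ on imaginary cubics}.$$
In the second case we suppress the factor $i$. Direct differentiation gives:

| $p$ | $Xp$ | $Yp$ |
|---|---|---|
| $x^3$ | $3x^2y$ | $3x^2z$ |
| $x\rho$ | $y\rho-2x^2y$ | $z\rho-2x^2z$ |
| $xq$ | $yq-2x^2y$ | $zq+2x^2z$ |
| $xyz$ | $y^2z-x^2z$ | $yz^2-x^2y$ |
| $x^2y$ | $-x^3+x\rho+xq$ | $2xyz$ |
| $y\rho$ | $-2x\rho-xq$ | $-2xyz$ |
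| $r$ | $-3xq$ | $6xyz$ |

In particular $\Omega x^3=6x\rho-6x^3$, $\Omega(x\rho)=4x^3-8x\rho$ and $\Omega(xyz)=-8xyz$.

The operators $X$ and $Y$ reverse parity in $x$. So (5) reduces to $\Omega H+H\Omega+6H+18$ on cubics odd in $x$, and to $18-2(XHX+YHY)$ on cubics even in $x$. Therefore
$$\begin{aligned}
M(x^3)&=(18-6\alpha)\,x^3+6(\alpha+\beta)\,x\rho,\\
M(x\rho)&=4(\alpha+\beta)\,x^3+(18-10\beta)\,x\rho,\\
M(x^2y)&=(18+6\alpha+4\beta+8\gamma)\,x^2y-2(\beta+\gamma)\,y\rho,\\
M(y\rho)&=-8(\beta+\gamma)\,x^2y+(18+4\beta+2\gamma)\,y\rho,\\
M(xyz)&=(18-10\gamma)\,xyz,\\
M(r)&=(18+6\gamma)\,r .
\end{aligned}$$
Substituting the two triples gives the blocks of $M$, with images written as columns:
$$\begin{array}{c|cccc}
&(x^3,\,x\rho)&(x^2y,\,y\rho)&xyz&r\\ \hline
\text{real}&\begin{pmatrix}0&0\\0&48\end{pmatrix}&\begin{pmatrix}32&16\\4&8\end{pmatrix}&8&24\\[3mm]
\text{imaginary}&\begin{pmatrix}12&8\\12&8\end{pmatrix}&\begin{pmatrix}4&16\\4&16\end{pmatrix}&48&0
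\end{array}$$
Since $M$ commutes with rotations of the $(y,z)$-plane, the last three columns also give its blocks on $(x^2z,z\rho)$, $xq$ and $\tilde r$. This accounts for all of $V$, and the kernel can be read off.

The eigenvalues of $M$ are real, and each block has nonnegative trace and determinant. So $M\ge0$. The operator $D\ge0$ is diagonal on the first real block and scalar on every other block, so it commutes with $M$. Hence $DM\ge0$. ∎

### 3.2. The dimension count

Suppose that $\Sigma$ is oriented and Hamiltonian stable. For constants $(c,t)\in V\times\mathbb R$ consider
$$u=Dc+t\,x^3:\Sigma\to V.$$
There are 21 real parameters, and $\int u=0$ imposes 20 linear conditions. Choose a solution $(c,t)\ne(0,0)$.

The operators $D$ and $M$ are symmetric, $D(x\rho)=0$ and $M(x^3)=0$. So (3) and Lemma 2 give, pointwise,
$$\langle u,(\Delta+6)u\rangle=\langle Dc+tx^3,\ Mc+6t\,x\rho\rangle=\langle Dc,Mc\rangle\ge0.$$
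Thus $Q(u)\le0$. Since $u$ has mean zero, stability forces $(\Delta+6)u=0$. That is,
$$Mc=-6t\,x\rho\quad\text{everywhere on }\Sigma. \tag{6}$$
In particular $c\neq0$, since otherwise $t=0$ as well.

### 3.3. The cubic $c$ determines the torus

If $C\equiv0$, then $K\equiv1$ and $\Sigma$ is the unit sphere. Its first positive eigenvalue is 2, which contradicts stability. So $C\not\equiv0$, and by holomorphicity $\{C\ne0\}$ is dense.

By (6) and Lemma 2, the constant cubic $c$ is expressed in the moving frame as
$$c=P+iR,\qquad P=ax^3+b\,x\rho.$$
Here $b=-t/8$ is constant and $R$ has the form (4). The other coefficients are smooth functions.

Fix a point where $C\ne0$. Choose the frame so that, at this point, $\nabla e_j=0$, $C_{112}=0$ and $C_{111}=\kappa>0$. By (2), differentiation along $e_1$ and $e_2$ acts on monomials as $X+iZ_1$ and $Y+iZ_2$, where
$$Z_1=\kappa(y\partial_y-z\partial_z),\qquad Z_2=-\kappa(z\partial_y+y\partial_z).$$
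Let $P_j,R_j$ be obtained by differentiating only the coefficients of $P,R$ along $e_j$. Then $dc=0$ gives
$$P_1+XP=Z_1R,\qquad P_2+YP=Z_2R,\qquad R_1+XR+Z_1P=0.$$
The $P_j$ are multiples of $x^3$, and the $Z_j$ preserve the degree in $x$. We compare coefficients.

* The $x^2$ terms of the first two equations are $(3a-2b)y=4\kappa(\ell_1y-\ell_2z)$ and $(3a-2b)z=-4\kappa(\ell_1z+\ell_2y)$. So $\ell_1=\ell_2=0$ and $b=\frac32a$.
* The terms of the first equation that are linear in $x$ give $s=0$.
* Its terms without $x$ give $b\,y\rho=3\kappa(my-\tilde mz)\rho$. So $\tilde m=0$ and $a=2\kappa m$.
* The coefficient of $xq$ in the third equation gives $-3m+2\kappa b=0$. So $m=\kappa a$.

Since $c\ne0$, we conclude that $a\ne0$ and $\kappa=1/\sqrt2$. Hence
$$c=a\Big(x^3+\tfrac32x\rho+\tfrac i{\sqrt2}\,r\Big)=3\sqrt3\,a\;v_0v_1v_2,\qquad v_k=\frac{x-i\sqrt2\,\big(y\cos\frac{2\pi k}3+z\sin\frac{2\pi k}3\big)}{\sqrt3}.$$

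The vectors $v_0,v_1,v_2$ form a unitary basis, and $x=(v_0+v_1+v_2)/\sqrt3$. By unique factorization, the three lines $\mathbb Cv_k$ depend only on $c$, and not on the point. So $\Phi$ maps $\{C\ne0\}$, and hence all of $\Sigma$, into the Clifford torus with these three axes. Being a local isometry, $\Phi$ is a finite covering of that torus.

It remains to find the degree. Parametrize the torus by $[e^{i\theta_0}:e^{i\theta_1}:e^{i\theta_2}]$ with $\sum\theta_k=0$, so that its metric is $\frac13\sum d\theta_k^2$. Its characters $e^{i\nu\cdot\theta}$ have eigenvalue $3|\nu|^2$, where $\nu$ ranges over the hexagonal lattice
$$\Lambda=\{\nu\in\mathbb Z^3:\textstyle\sum\nu_k=0\}.$$
The first positive eigenvalue is 6, so the Clifford torus itself is stable.

A nontrivial covering has a strictly larger lattice of frequencies in the plane $\sum\nu_k=0$. Every point of this plane is within distance $\sqrt{2/3}$ of $\Lambda$. The larger lattice therefore contains some $\nu$ with $0<3|\nu|^2\le2$, and the covering is unstable. This proves (a). ∎

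## 4. Nonorientable surfaces

We use two classical facts about a nonzero solution of $\Delta f=-6f$ on $\Sigma$; see [Ch].

* By Courant's theorem, $f$ has at most $\operatorname{Ind}_0+2$ nodal domains.
* Each zero has finite order $k$, and the leading Taylor term there is a harmonic polynomial in isothermal coordinates. The zero set is a finite graph, possibly with circle components, in which $2k$ arcs leave a zero of order $k$.

Put $w(f)=\sum(k-1)$, summed over the zeros of $f$. The zero set has Euler characteristic $-w(f)$, and each nodal domain has Euler characteristic at most 1. Hence
$$\operatorname{Ind}_0+2\ \ge\ \chi+w(f). \tag{7}$$

**Proposition 3.** If $\Sigma$ is nonorientable and $\chi\le0$, then $\operatorname{Ind}_0\ge\chi+2$.

*Proof.* Let $(\cdot,\cdot)$ be the Hermitian product of $\mathbb C^3$, linear in the first variable. For $A$ in the 8-dimensional real space of trace-free Hermitian matrices, define a function and a vector field on $\Sigma$ by
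$$f=f_A=(Ax,x),\qquad \xi=\xi_A=2\operatorname{Im}(Ae_j,x)\,e_j.$$
Neither depends on the lift or the frame. By (2) we have $f_j=2\operatorname{Re}(Ae_j,x)$ and, at a point where $\nabla e_j=0$,
$$\partial_k(Ae_j,x)=-\delta_{jk}f+iC_{jkl}(Ae_l,x)+(Ae_j,e_k).$$
Take the trace of the real part, using $\operatorname{tr}A=0$, and symmetrize the imaginary part. This gives
$$\Delta f=-6f,\qquad (\mathcal L_\xi g)_{jk}=2C_{jkl}f_l, \tag{8}$$
where $g$ is the induced metric.

The variation of Gauss curvature under a trace-free variation $\dot g$ of the metric is $\frac12\operatorname{div}\operatorname{div}\dot g$. Since $C$ is divergence-free, (8) implies
$$\xi(K)=C_{jkl}\,f_{jkl}. \tag{9}$$

**Case 1: the map $A\mapsto f_A$ is injective.** Let $p$ be a minimum point of $K$. Since $\chi\le0$, we have $K(p)\le0$ and so $C(p)\ne0$.

Vanishing of $f_A$ to order at least 3 at $p$ imposes at most $1+2+2$ linear conditions, because leading terms are harmonic. By (9) and $dK(p)=0$, the cubic term is then a harmonic cubic orthogonal to $C(p)$. One more condition makes it vanish. Since $8-6=2$, there is a 2-dimensional space $E$ of eigenfunctions vanishing to order at least 4 at $p$.

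By (7), it suffices to find a nonzero $f\in E$ with $w(f)\ge4$. Suppose there is none. Then every nonzero member of $E$ vanishes to order exactly 4 at $p$ and has no other critical zero.

The quartic term now identifies $E$ with the plane of harmonic quartics. So $E$ has a basis $f,h$ with $f+ih=\zeta^4+O(|\zeta|^5)$, in a complex coordinate $\zeta$ centred at $p$. Consider the 1-form
$$\omega=f\,dh-h\,df.$$
Near $p$ it equals $4|\zeta|^6\operatorname{Im}(\bar\zeta\,d\zeta)+O(|\zeta|^8)$. Thus $p$ is an isolated zero of index $+1$.

Let $p'$ be any other zero of $\omega$. The function $f(p')h-h(p')f\in E$ has a critical zero at $p'$, so it vanishes identically. Hence $f(p')=h(p')=0$. Moreover $df$ and $dh$ are independent at $p'$, since otherwise a nonzero member of $E$ would have a critical zero there. So $(f,h)$ are local coordinates centred at $p'$, and $\omega$ has index $+1$ there too.

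The Poincaré–Hopf theorem gives $\chi\ge1$, a contradiction.

**Case 2: $f_A\equiv0$ for some $A\ne0$.** For every such $A$, the field $\xi_A$ is Killing by (8). It is also nonzero. Otherwise $Ax$ would be Hermitian-orthogonal to $x,e_1,e_2$, so $Ax\equiv0$; differentiating would give $Ae_j=0$, and hence $A=0$.

The zeros of a nonzero Killing field are isolated and have index $+1$. So $\chi=0$, and $\Sigma$ is a Klein bottle. By uniformization it is conformally the quotient of the Euclidean $(s,t)$-plane by the group generated by
$$(s,t)\mapsto(s+L,t),\qquad (s,t)\mapsto(-s,t+\pi)$$
for some $L>0$.

A Killing field lifts to a doubly periodic holomorphic vector field, which is constant. Invariance under the second generator makes it a multiple of $\partial_t$. Consequently $g=\mu(s)(ds^2+dt^2)$. Also, $A\mapsto\xi_A$ embeds the kernel of $A\mapsto f_A$ in a line. The eigenvalue 6 therefore has multiplicity at least 7.

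Expand an eigenfunction in a Fourier series in $t$. The coefficients of $\cos kt$ and $\sin kt$ are $L$-periodic solutions of
$$h''+(6\mu-k^2)h=0,\qquad h(-s)=(-1)^kh(s).$$
For each $k$, the parity condition determines $h$ up to a scalar. The modes $k=0,1,2$ thus contribute at most $1+2+2=5$ dimensions. So there is a nonzero solution $h$ for some $k\ge3$.

The functions $h(s)\cos((k-2)t)$ and $h(s)\sin((k-2)t)$ descend to $\Sigma$ and have mean zero. On any nonzero linear combination of them, $Q$ is a positive multiple of
$$\int_0^L\big(h'^2+(k-2)^2h^2-6\mu h^2\big)\,ds=\big((k-2)^2-k^2\big)\int_0^Lh^2\,ds<0.$$
Hence $\operatorname{Ind}_0\ge2=\chi+2$. ∎

### Proof of (b) and (c)

Suppose first that $\chi=1$. The orientation cover is a sphere, which has no nonzero holomorphic cubic differential. So $C=0$, and by (2) the map $\Phi$ covers a totally geodesic $\mathbb{RP}^2$. Comparing Euler characteristics shows that the degree is 1.

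On the unit sphere the only eigenvalue in $(0,6)$ is 2. Its eigenspace is 3-dimensional and consists of odd functions. Thus $\operatorname{Ind}_0=0$ and $\operatorname{Ind}=\operatorname{Ind}_1=3$.

Now suppose that $\chi\le0$. Proposition 3 gives $\operatorname{Ind}_0\ge2$ when $\chi=0$, and $\operatorname{Ind}_0\ge1$ when $\chi=-1$. This proves (b). Finally, $b_1=1-\chi$, so (1) and Propositions 1 and 3 give
$$\operatorname{Ind}\ \ge\ (1-\chi)+(\chi+2)+1=4.$$
This proves (c). ∎
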